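\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{restated}{Theorem \ref{thm:main} (restated)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\pE}{\widetilde{\mathbf{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pmo}{\{-1,1\}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Typ}{\mathrm{Typ}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\CP}{\mathsf{CP}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\C}{\mathcal{C}}

\title{Space Lower Bounds for Cutting Planes\\ with Small Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
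\maketitle

\begin{abstract}
We prove a polynomial lower bound on the number of inequalities that a cutting planes refutation with small coefficients must keep in memory. For every large $n$ there is an unsatisfiable $9$-CNF on $n$ variables, with at most $n^3$ clauses, such that any refutation that stores at most $s$ inequalities at a time and uses coefficients of magnitude at most $W$ satisfies $s\log(nW+1)\geq n^{1/150}$. The bound holds for refutations of any length, and for semantic inferences. With unrestricted coefficients, five inequalities always suffice (Galesi, Pudl\'ak, and Thapen (CCC 2015)). To our knowledge, no superconstant lower bound was previously known for polynomially bounded coefficients.

The proof combines adaptive restrictions and anti-concentration for threshold gates with a pseudo-expectation for Tseitin formulas and density-restoring partitions.
\end{abstract}

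\section{Introduction}

A basic aim of proof complexity is to determine the resources needed to certify that a CNF formula is unsatisfiable. After length, the most studied resource is \emph{space}: the number of lines that a verifier has to remember at once, if lines may be erased when they are no longer needed~\cite{ET,ABRW}. Linear lower bounds on space are known for resolution~\cite{ET,ABRW} and, when monomials are counted, for polynomial calculus~\cite{BG}.

Much less is known for the cutting planes system $\CP$~\cite{CCT}, whose lines are integer linear inequalities, that is, threshold gates. Exponential lower bounds on length have been available since the 90s~\cite{BPR,Pud}. However, Galesi, Pudl\'ak, and Thapen~\cite{GPT} showed that \emph{every} unsatisfiable CNF has a $\CP$ refutation that stores only five inequalities. Their refutation runs through all assignments in lexicographic order. It records its progress in a single inequality with exponentially large coefficients.

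Are such coefficients necessary? Let $\CP^*$ denote cutting planes with polynomially bounded coefficients. The problem of proving a superconstant space lower bound for $\CP^*$, for any formula at all, was left open in~\cite{GPT} and is discussed again in~\cite{dRMNPRV,BN}. Our main result solves it, with a polynomial lower bound for formulas of constant width.

\begin{theorem}
\label{thm:main}
For all large enough $n$, there is an unsatisfiable $9$-CNF $\Phi_n$ on $n$ variables with at most $n^3$ clauses for which the following holds. If $\Phi_n$ has a semantic cutting planes refutation in space $s$ with coefficients of magnitude at most $W\geq 1$, then
\[
s\cdot\log(nW+1)\geq n^{1/150}.
\]
\end{theorem}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:lb}. Together with the upper bound of~\cite{GPT}, it separates $\CP$ from $\CP^*$ with respect to space alone.

\begin{corollary}
\label{cor:sep}
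The formula $\Phi_n$ has $\CP$ refutations in space $5$, but requires space $\Omega(n^{1/150}/\log n)$ in $\CP^*$. Every $\CP$ refutation of $\Phi_n$ in constant space contains a coefficient of magnitude $2^{\Omega(n^{1/150})}$.
\end{corollary}

The same bounds hold for the complete tree contradiction $\CT_n$ studied in~\cite{GPT}, which consists of all $2^n$ clauses of width $n$ (Corollary~\ref{cor:ct}). We have not tried to optimize the exponent. Our results do not address whether $\CP$ and $\CP^*$ can be separated with respect to length.

\subsection{Related work}

Earlier lower bounds that involve cutting planes space either restrict the coefficients severely or also restrict the length. We take these in turn, and then describe the work on threshold gates that we build on.

\paragraph{Space alone.} The closest result is that of Galesi, Pudl\'ak, and Thapen~\cite{GPT}. They showed that $\CT_n$ requires space $\Omega(\log\log\log n)$ when all coefficients are bounded by a \emph{constant}. They observe that the number of assignments excluded by the memory grows by at most one in each step, and that a few inequalities with a few distinct coefficients cannot realize every such number. We also start from the observation that the excluded set grows slowly. Their counting step relies on many variables having equal coefficients, which need not happen in $\CP^*$.

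\paragraph{Length-space trade-offs.} Huynh and Nordstr\"om~\cite{HN}, G\"o\"os and Pitassi~\cite{GP}, and de Rezende, Nordstr\"om, and Vinyals~\cite{dRNV} used communication complexity to show that certain formulas have no refutation that is both short and of small space. De Rezende, Meir, Nordstr\"om, Pitassi, Robere, and Vinyals~\cite{dRMNPRV} separated $\CP$ from $\CP^*$ when length and space are bounded simultaneously. These arguments run a search over the steps of the refutation, so they give no space bound for refutations of exponential length.

\paragraph{Restrictions of threshold gates.} Chen, Santhanam, and Srinivasan~\cite{CSS} proved average-case lower bounds for threshold circuits from the following idea. After a random restriction, a threshold gate is usually \emph{imbalanced}: its linear form is far from the threshold, compared with what the surviving variables can contribute. Their proof uses anti-concentration and the critical index~\cite{Ser,DGJSV}. The few variables on which this picture fails are then fixed, and the process is repeated, once for each layer of the circuit. We apply this scheme to successive memory configurations of a refutation in place of successive layers of a circuit.

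\subsection{Proof techniques}

Let $U_t$ be the set of assignments excluded by the memory at time $t$. It starts out empty and ends up containing everything. We show that every refutation in small space must at some point imitate lexicographic enumeration. More precisely, we find a time $t$ and moves numbered $0,\ldots,J-1$, on disjoint blocks of variables, with the following property. For each $j$, there is an assignment that move $j$ pushes into $U_t$, although no combination of the moves $i>j$ does so. Some stored inequality must then give move $j$ more weight than all later moves together. If $J>s\log(nW+1)$, this is impossible. This last doubling step is the classical argument that some threshold functions need large weights~\cite{MK,Beigel}.

The moves come from a nested sequence of restrictions and time intervals. Suppose that the restricted domain $F$ is wholly outside the excluded set at the start of an interval, and wholly inside it at the end. We choose a subinterval $[p,q]$ in which about half of $F$ is excluded and the excluded set hardly changes. We then restrict further, to a set $F'$ that becomes excluded during $[p,q]$ and on which all gates stored at time $p$ are constant. Later moves stay inside $F'$, so these gates cannot see them.

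The difficulty is that $F'$ is an extremely atypical part of $F$. Once the blocks used by the later moves take values from $F'$, the set $U_p$ might have no boundary left on which to find the current move. This is where we use imbalance. Our structural lemma (Lemma~\ref{lem:msl}, proved in Section~\ref{sec:msl}) says that at a random point of $F$, no small set of blocks can flip a gate unless one of them takes an exceptional value. A Chernoff-type bound shows that $F'$ can be chosen with few exceptional blocks, and we fix those blocks completely.

For $\CT_n$, sizes in this argument can be measured by the uniform distribution. For a formula of polynomial size this fails, because under any distribution some clause is falsified with inverse polynomial probability. We therefore compose a Tseitin formula with the index gadget~\cite{RM} and use a \emph{signed} measure built from Grigoriev's pseudo-expectation~\cite{Gri}. On sets defined by a few inequalities, this measure is nonnegative and ignores violated clauses, up to an exponentially small error. It is also close to the uniform measure on such sets, which lets us apply the structural lemma. We prove these facts in Section~\ref{sec:pm}, using the density-restoring partition of G\"o\"os, Pitassi, and Watson~\cite{GPW}. Testing rectangles against a pseudo-expectation is an idea from lower bounds for linear programs~\cite{CLRS,KMR}.

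\section{Preliminaries}

Logarithms are binary. The \emph{density} of a subset of a finite set is the fraction of the elements that it contains.

\subsection{Threshold gates and refutations}

We write an inequality over variables in $\{0,1\}$ as $\ell\leq 0$, where $\ell$ is an affine form with integer coefficients. We also call $\ell$ a \emph{gate}. A bound on coefficients never applies to the constant term.

\begin{definition}[Semantic refutations]
A \emph{configuration} is a set of gates. A \emph{semantic cutting planes refutation} of a CNF $\Phi$ is a sequence of configurations $\C_0,\ldots,\C_L$ such that $\C_0=\emptyset$, no Boolean assignment satisfies $\C_L$, and for each $t\geq1$ there is a clause $A$ of $\Phi$ such that every Boolean assignment satisfying $\C_{t-1}$ and $A$ also satisfies $\C_t$. The \emph{space} of the refutation is $\max_t|\C_t|$.
\end{definition}

Downloading an axiom, applying a cutting planes rule, and erasing an inequality are all steps of this kind. Hence our lower bounds apply to ordinary refutations.

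\subsection{Fourier analysis and anti-concentration}

For $S\subseteq[N]$, let $\chi_S(z)=\prod_{i\in S}z_i$. For $h=\sum_S\widehat h(S)\chi_S$ we use the weighted norm
\[
\norm{h}=\sum_S2^{|S|}\,|\widehat h(S)|.
\]
We have $|h(z)|\leq\norm{h}$ for all $z$. If $h$ and $h'$ depend on disjoint sets of variables, then $\norm{hh'}=\norm h\,\norm{h'}$.

\begin{fact}[Level-$k$ inequality]
\label{fac:level}
Let $D\geq1$ and let $Y$ be a subset of a Boolean cube of density at least $2^{-D}$. Then $\sum_{|S|=k}\bigl(\E_{y\in Y}\chi_S(y)\bigr)^2\leq 4D^k$ for every $k$.
\end{fact}

\begin{proof}
Hypercontractivity (see~\cite{OD}) states that $\sum_S(\gamma-1)^{|S|}\widehat f(S)^2\leq(\E|f|^\gamma)^{2/\gamma}$ for $\gamma\in[1,2]$. Take $\gamma=1+1/D$, and let $f$ be the indicator of $Y$ divided by its density. The right hand side is at most $2^{2D(\gamma-1)}=4$.
\end{proof}

For a real random variable $Z$, let $Q(Z,\lambda)=\sup_a\Pr[a\leq Z\leq a+\lambda]$.

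\begin{theorem}[Kolmogorov--Rogozin inequality~\cite{Rog}]
\label{thm:KR}
There is an absolute constant $c_0$ such that for all independent real random variables $Z_1,\ldots,Z_B$ and all $\lambda>0$,
\[
Q\Bigl(\sum_\beta Z_\beta,\lambda\Bigr)\leq c_0\Bigl(\sum_\beta\bigl(1-Q(Z_\beta,\lambda)\bigr)\Bigr)^{-1/2}.
\]
\end{theorem}

\subsection{Tseitin formulas and their pseudo-expectation}

There is a constant $\kappa>0$ such that for every large multiple $N$ of $3$, some simple $3$-regular graph with vertex set $V$ and edge set $[N]$ has $|\partial A|\geq\kappa|A|$ whenever $|A|\leq|V|/2$ (see~\cite{HLW}). Here $\partial A$ is the set of edges leaving $A$. Fix signs $c_v\in\pmo$ with $\prod_vc_v=-1$. The \emph{Tseitin formula} $\psi$ expresses each constraint $\prod_{i\ni v}z_i=c_v$ by four clauses of width $3$. It is unsatisfiable.

Let $d=\lfloor\kappa|V|/5\rfloor=\Omega(N)$. Following Grigoriev~\cite{Gri}, define a linear functional $\pE$ on all functions $\pmo^N\to\mathbb R$ by
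\[
\pE[\chi_S]=\begin{cases}\prod_{v\in A}c_v&\text{if $|S|\leq d$ and $S=\partial A$ for some $A$ with $|A|<|V|/2$,}\\0&\text{otherwise.}\end{cases}
\]
The set $A$ is unique because the graph is connected. The next statement is standard.

\begin{proposition}
\label{prop:local}
Let $K\subseteq[N]$ with $|K|\leq d$. On functions of $z_K$, the functional $\pE$ is the expectation under the uniform distribution on a nonempty set $Z_K\subseteq\pmo^K$. No element of $Z_K$ falsifies a clause of $\psi$.
\end{proposition}

\begin{proof}
Delete the edges in $K$. The components with at most $|V|/2$ vertices have total size at most $2|K|/\kappa<|V|$, so some component has more than $|V|/2$ vertices. Pick a vertex $v_0$ in it, and choose $z$ uniformly subject to the constraints at all $v\neq v_0$. These constraints are linearly independent. Hence $\E\chi_S(z)=\prod_{v\in A}c_v$ if $S=\partial A$ with $v_0\notin A$, and $\E\chi_S(z)=0$ otherwise.

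If $\partial A\subseteq K$, then $A$ is a union of components, so $v_0\notin A$ exactly when $|A|<|V|/2$. Thus $\E\chi_S(z)=\pE[\chi_S]$ for all $S\subseteq K$. The projection $z_K$ is uniform on an affine subspace, which we take as $Z_K$. Finally, the three edges at $v_0$ do not all lie in $K$, so $z_K$ falsifies no clause.
\end{proof}

For a partial assignment $\sigma$ to $z$, let $|\sigma|$ be the number of variables that it sets, and let $\one_\sigma$ be the indicator of agreeing with it. We call $\sigma$ \emph{consistent} if $|\sigma|\leq d$ and $\pE[\one_\sigma]>0$.

\begin{fact}
\label{fac:cons}
\begin{enumerate}
\item A consistent assignment falsifies no clause of $\psi$. Its sub-assignments are consistent. It has a consistent extension to every larger set of at most $d$ variables.
\item If $\sigma$ is consistent and extends $\rho$, then $\pE[\one_\sigma]\geq2^{-(|\sigma|-|\rho|)}\,\pE[\one_\rho]$. In particular, $\pE[\one_\sigma]\geq 2^{-|\sigma|}$.
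\item Let $|\sigma|\leq d/4$, and let $h$ depend only on variables that $\sigma$ leaves unset. If $\sigma$ is consistent, then $|\pE[\one_\sigma h]|\leq\norm h\cdot\pE[\one_\sigma]$. Otherwise, $|\pE[\one_\sigma h]|\leq\norm h\cdot2^{-3d/4}$.
\end{enumerate}
\end{fact}

\begin{proof}
Points 1 and 2 are immediate from Proposition~\ref{prop:local}. For point 3 it suffices to take $h=\chi_S$. If $|S|\leq3d/4$, the proposition gives $|\pE[\one_\sigma\chi_S]|\leq\pE[\one_\sigma]$, which proves both bounds. If $|S|>3d/4$, note that the Fourier coefficients of $\one_\sigma\chi_S$ have absolute sum $1$. So $|\pE[\one_\sigma\chi_S]|\leq1\leq2^{|S|}2^{-3d/4}$. For consistent $\sigma$ we also have $2^{-3d/4}\leq\pE[\one_\sigma]$, by point 2.
\end{proof}

\subsection{The hard formula}
\label{sec:formula}

Let $J$ be the largest multiple of $3$ with $2J^{148}\leq n$. We assume throughout that $n$ is large, so that $J\geq n^{1/150}$. Our parameters are
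\begin{equation}
\label{eq:params}
g=J^3,\quad B=J^9,\quad N=Bg,\quad m=J^{136},\quad\varepsilon=J^{-28},\quad\delta=2^{-J^6},\quad\zeta=2^{-J^9}.
\end{equation}

For each $i\in[N]$, the formula $\Phi_n$ has \emph{table} variables $y_{i,1},\ldots,y_{i,m}$ and \emph{pointer} variables $\pi_{i,1},\ldots,\pi_{i,m-1}$. Put $\pi_{i,0}=1$ and $\pi_{i,m}=0$. We say that $i$ \emph{selects} $a\in[m]$ if $\pi_{i,a-1}=1$ and $\pi_{i,a}=0$. For each clause $A(z_i,z_{i'},z_{i''})$ of $\psi$ and all $a,a',a''\in[m]$, we include the clause
\[
\text{``if $i,i',i''$ select $a,a',a''$ respectively, then $A(y_{i,a},y_{i',a'},y_{i'',a''})$.''}
\]
These clauses have width at most $9$, and there are $4|V|m^3\leq n^3$ of them. Every $i$ selects at least one position, so $\Phi_n$ is unsatisfiable. We have used $N(2m-1)\leq n$ variables. The remaining ones do not occur, and we set them to $0$.

We consider only assignments in which $\pi_{i,a}=1$ exactly when $a<x_i$, for some $x_i\in[m]$. Writing table entries as signs, we identify these assignments with the points $\omega=(x,y)$ of $\Omega=[m]^N\times\pmo^{[N]\times[m]}$. Define $z(\omega)\in\pmo^N$ by $z_i(\omega)=y_{i,x_i}$. If $\omega$ falsifies a clause of $\Phi_n$, then $z(\omega)$ falsifies the clause of $\psi$ from which it was obtained.

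Partition $[N]$ into $B$ \emph{blocks} of size $g$. Then $\Omega=\prod_\beta\Omega_\beta$, where $\Omega_\beta=[m]^\beta\times\pmo^{\beta\times[m]}$. Every gate can be written as
\[
\ell(\omega)=\ell_0+\sum_\beta\ell_\beta(\omega_\beta),\qquad\ell_\beta(\omega_\beta)=\ell^X_\beta(x_\beta)+\ell^Y_\beta(y_\beta).
\]
If its coefficients have magnitude at most $W$, then each of $\ell_\beta^X$ and $\ell_\beta^Y$ takes at most $nW+1$ values, all of them integers.

We say that $X\subseteq[m]^\beta$ is \emph{spread} on $G\subseteq\beta$ if $\Pr_{x\in X}[x_S=a]\leq m^{-|S|/2}$ for all $S\subseteq G$ and $a\in[m]^S$. The following estimate is of a kind familiar from communication complexity~\cite{GKKRW,GPW}.

\begin{lemma}
\label{lem:flat}
Let $X\subseteq[m]^\beta$ be spread on $G$, and let $Y\subseteq\pmo^{\beta\times[m]}$ have density at least $2^{-9J^4}$. Then
\[
\E_{x\in X}\ \sum_{\emptyset\neq S\subseteq G}2^{|S|}\Bigl|\E_{y\in Y}\prod_{i\in S}y_{i,x_i}\Bigr|\leq\varepsilon/2.
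\]
In particular, for a uniform point of $X\times Y$, the probability of each value of $z_G$ is $2^{-|G|}(1+h(z_G))$, for a function $h$ with $\norm h\leq\varepsilon$. So every value of $z_G$ occurs.
\end{lemma}

\begin{proof}
Let $D=9J^4$ and fix $S$ of size $k$. Different values of $x_S$ give different monomials $\prod_{i\in S}y_{i,x_i}$. By Cauchy--Schwarz, spreadness and Fact~\ref{fac:level},
\[
\E_x\Bigl|\E_y\prod_{i\in S}y_{i,x_i}\Bigr|\leq\bigl(m^{-k/2}\cdot4D^k\bigr)^{1/2}.
\]
There are at most $g^k$ sets of size $k$. The sum is therefore at most $2\sum_{k\geq1}\lambda^k$, where $\lambda=2g\sqrt D\,m^{-1/4}=6J^{-29}$. This is at most $\varepsilon/2$.
\end{proof}

\subsection{Restrictions and pseudo-measures}

Our restrictions confine each block to a large rectangle. Unlike subcubes, they can make a gate of full fan-in exactly constant while leaving nearly all blocks alive.

\begin{definition}[Restrictions]
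\label{def:restr}
Let $0\leq j\leq J$. A \emph{restriction of level $j$} is a nonempty set $F=\prod_\beta F_\beta$ with $F_\beta=X_\beta\times Y_\beta\subseteq\Omega_\beta$, together with a consistent assignment $\rho$ to a set $I\subseteq[N]$, such that the following hold.
\begin{enumerate}
\item For $i\in I$, the pointer $x_i$ is constant on $F$, and $z_i=\rho_i$ on $F$.
\item Every block is frozen or live. A block $\beta$ is \emph{frozen} if $\beta\subseteq I$ and $F_\beta$ is a single point. It is \emph{live} if $X_\beta$ is spread on $\beta\setminus I$ and $Y_\beta$ has density at least $2^{-5jg}$.
\item $\cost(F)\leq120jJ^{10}$, where
\[
\cost(F)=\sum_\beta\Bigl(|\beta\cap I|+\log\frac{m^{|\beta\setminus I|}}{|X_\beta|}\Bigr).
\]
\end{enumerate}
A restriction $F'$ \emph{refines} $F$ if $F'\subseteq F$ and its assignment extends that of $F$.
\end{definition}

The logarithms in the cost are nonnegative, so $|I|\leq\cost(F)\leq120J^{11}\leq d/4$. A live block is never a single point. Hence a block that is live in a refinement of $F$ is also live in $F$.

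Let $\mu_F$ be the uniform probability measure on $F$. For $R\subseteq F_\beta$, we also write $\mu_F(R)=|R|/|F_\beta|$.

\begin{definition}[Pseudo-measure]
For $E\subseteq F$ and $v\in\pmo^{[N]\setminus I}$, let
\[
\varphi_E(v)=2^{N-|I|}\Pr_{\omega\in F}\bigl[\omega\in E\text{ and }z(\omega)_{[N]\setminus I}=v\bigr],\qquad\nu_F(E)=\frac{\pE[\one_\rho\,\varphi_E]}{\pE[\one_\rho]}.
\]
For general $E\subseteq\Omega$, the expressions $\mu_F(E)$ and $\nu_F(E)$ refer to $E\cap F$.
\end{definition}

Thus $\nu_F$ is a signed measure. For $R\subseteq F_\beta$, define $\varphi_R$ in the same way, as a function of $z_{\beta\setminus I}$. Its constant Fourier coefficient is $\mu_F(R)$. For a product set $E=\prod_\beta R_\beta$ we have $\varphi_E=\prod_\beta\varphi_{R_\beta}$, and so Fact~\ref{fac:cons} gives
\begin{equation}
\label{eq:prod}
|\nu_F(E)|\leq\prod_\beta\norm{\varphi_{R_\beta}}.
\end{equation}

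\begin{definition}[Grids]
A \emph{grid} on $F$ consists of a partition of each $X_\beta$ and of each $Y_\beta$ into at most $2^{3J}$ parts. A \emph{class} of block $\beta$ is the product of a part of $X_\beta$ and a part of $Y_\beta$. A \emph{cell} is a product of classes, one from each block.
\end{definition}

\section{The space lower bound}
\label{sec:lb}

We first state the two lemmas on which the proof rests. They are proved in Sections~\ref{sec:msl} and~\ref{sec:pm}.

For a set $T$ of blocks and values $w=(w_\beta)_{\beta\in T}$, let $\omega^{T\leftarrow w}$ be the point obtained from $\omega$ by substituting these values. The first lemma plays the role of the structural lemma of~\cite{CSS}.

\begin{lemma}[Structural lemma for threshold gates]
\label{lem:msl}
Let $F=\prod_\beta F_\beta$, let $\C$ be a set of at most $s$ gates, and let $r,k\geq1$. There are sets $\Typ_\beta\subseteq F_\beta$ with the following properties, where $\eta_\beta=1-\mu_F(\Typ_\beta)$.
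\begin{enumerate}
\item Membership in $\Typ_\beta$ depends only on the values $(\ell_\beta)_{\ell\in\C}$, and $\sum_\beta\eta_\beta\leq sr$.
\item For every set $T$ of at most $k$ blocks and every $w\in\prod_{\beta\in T}\Typ_\beta$,
\[
\Pr_{\omega\in F}\bigl[\text{some gate of $\C$ holds at exactly one of $\omega$ and $\omega^{T\leftarrow w}$}\bigr]\leq\sum_{\beta\in T}\eta_\beta+O\Bigl(\frac{sk}{\sqrt r}\Bigr).
\]
\end{enumerate}
\end{lemma}

\begin{lemma}[Pseudo-measure lemma]
\label{lem:pm}
Let $F$ be a restriction of level $j<J$. Fix a grid on $F$, and let $E$ be a union of its cells.
\begin{enumerate}
\item For every block, $\sum_R\norm{\varphi_R-\mu_F(R)}\leq\varepsilon$, where $R$ ranges over the classes of that block.
\item $|\nu_F(E)-\mu_F(E)|\leq2B\varepsilon$.
\item $\nu_F(E)\geq-\zeta$.
\item If $\nu_F(E)>\zeta$, then some cell of $E$ contains a restriction $H$ of level $j+1$ that refines $F$ and has $\cost(H)\leq\cost(F)+12J^{10}$.
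\item If some clause of $\Phi_n$ is falsified by all points of $E$, then $\nu_F(E)\leq\zeta$.
\end{enumerate}
\end{lemma}

Until the end of the proof of Theorem~\ref{thm:main}, we fix a refutation $\C_0,\ldots,\C_L$ of $\Phi_n$ in space $s$ with coefficients of magnitude at most $W$. We assume, for contradiction, that
\begin{equation}
\label{eq:assume}
s\log(nW+1)<J.
\end{equation}
In particular, $s<J$. Let $U_t\subseteq\Omega$ be the set of points that violate some gate of $\C_t$.

Any two configurations \emph{generate} a grid on $F$: partition each $X_\beta$ and each $Y_\beta$ according to the values of $\ell^X_\beta$ and of $\ell^Y_\beta$, for all gates $\ell$ of the two configurations. By~\eqref{eq:assume}, each of these partitions has at most $2^{2J}$ parts. Every Boolean combination of $U_t$ and $U_{t'}$ meets $F$ in a union of cells of the grid generated by $\C_t$ and $\C_{t'}$.

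\subsection{One round of restriction}

We say that $F$ is \emph{swept} during $[t_0,t_1]$ if $F\cap U_{t_0}=\emptyset$ and $F\subseteq U_{t_1}$.

\begin{lemma}[Restriction lemma]
\label{lem:round}
Let $F$ be a restriction of level $j<J$ that is swept during $[t_0,t_1]$. There are times $t_0\leq p<q\leq t_1$ and a restriction $F'$ of level $j+1$ that refines $F$ and is swept during $[p,q]$, such that:
\begin{enumerate}
\item[(a)] $\nu_F(U_t\triangle U_p)\leq\delta$ for all $t$ with $p\leq t<q$;
\item[(b)] $\ell_\beta$ is constant on $F'_\beta$ for every $\ell\in\C_p$ and every block $\beta$;
\item[(c)] for every set $T$ of at most $J$ live blocks of $F'$ and every $w\in\prod_{\beta\in T}F'_\beta$,
\[
\frac15\leq\Pr_{\omega\in F}\bigl[\omega^{T\leftarrow w}\in U_p\bigr]\leq\frac45.
\]
\end{enumerate}
\end{lemma}

\paragraph{Proof idea.} A refutation can erase inequalities, so the sets $U_t$ need not increase. But their pseudo-measure must eventually rise, so there is a short stretch in which gains make up at least half of the change. We take $F'$ inside the set gained in that stretch. This set has pseudo-measure more than $\delta/2$, which is enough to avoid the cells in which many blocks are atypical.

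\begin{proof}
Write $\nu=\nu_F$ and $\mu=\mu_F$. The construction has three phases.

\paragraph{Phase 1.} We choose $p$ and $q$. By the definition of a refutation, all points of $U_t\setminus U_{t-1}$ falsify a single clause. Points 3 and 5 of Lemma~\ref{lem:pm} therefore give
\[
\nu(U_t)-\nu(U_{t-1})=\nu(U_t\setminus U_{t-1})-\nu(U_{t-1}\setminus U_t)\leq2\zeta.
\]
Also $\nu(U_{t_0})=0$ and $\nu(U_{t_1})\geq1-2B\varepsilon$. Let $t''$ be the first time in $[t_0,t_1]$ with $\nu(U_{t''})\geq2/3$. Let $t'$ be the last time before $t''$ with $\nu(U_{t'})\leq1/3$. For $t'\leq t<t''$ we have $1/3-2\zeta\leq\nu(U_t)<2/3$. By point 2 of Lemma~\ref{lem:pm},
\begin{equation}
\label{eq:half}
1/4\leq\mu(U_t)\leq3/4\qquad\text{for }t'\leq t<t''.
\end{equation}

Define checkpoints as follows. The first one is $t'$. After a checkpoint $p$, the next one is the least $q\in(p,t'']$ with $\nu(U_q\triangle U_p)>\delta$, if such a $q$ exists. The last checkpoint $p^*$ satisfies
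\[
\nu(U_{t''})-\nu(U_{p^*})=\nu(U_{t''}\triangle U_{p^*})-2\nu(U_{p^*}\setminus U_{t''})\leq\delta+2\zeta.
\]
Since $\nu(U_{t''})-\nu(U_{t'})\geq1/3$, there are consecutive checkpoints $p<q$ with $\nu(U_q)\geq\nu(U_p)$. Fix such a pair. Property (a) holds by the choice of $q$, and~\eqref{eq:half} applies to $p$. The quantities $\nu(U_q\setminus U_p)$ and $\nu(U_p\setminus U_q)$ sum to more than $\delta$, and the first is at least the second. Hence
\begin{equation}
\label{eq:gain}
\nu(U_q\setminus U_p)>\delta/2.
\end{equation}

\paragraph{Phase 2.} We restrict to a cell with few atypical blocks. Apply Lemma~\ref{lem:msl} to $F$ and $\C_p$ with $r=J^5$ and $k=J$. We get sets $\Typ_\beta$ with $\sum_\beta\eta_\beta\leq J^6$. In the grid generated by $\C_p$ and $\C_q$, each class of block $\beta$ is either contained in $\Typ_\beta$ or disjoint from it. In the second case we call the class \emph{atypical}.

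Give weight $2$ to atypical classes and weight $1$ to the others. By point 1 of Lemma~\ref{lem:pm}, the weighted sum of $\norm{\varphi_R}$ over the classes of block $\beta$ is at most $1+\eta_\beta+2\varepsilon$. By~\eqref{eq:prod}, the sum of $|\nu(\cdot)|$ over the cells with more than $3J^6$ atypical classes is therefore at most
\[
2^{-3J^6}\prod_\beta(1+\eta_\beta+2\varepsilon)\leq2^{-3J^6}e^{J^6+1}\leq\delta/4.
\]
Remove these cells from $F\cap(U_q\setminus U_p)$. By~\eqref{eq:gain}, what remains has pseudo-measure more than $\delta/4>\zeta$. By point 4 of Lemma~\ref{lem:pm}, one of the remaining cells contains a restriction $H$ of level $j+1$ that refines $F$, with $\cost(H)\leq\cost(F)+12J^{10}$.

\paragraph{Phase 3.} We fix the exceptional blocks. Call $\beta$ \emph{exceptional} if $H_\beta$ lies in an atypical class or if $\eta_\beta>1/(100J)$. There are at most $3J^6+100J^7\leq101J^7$ such blocks. By Fact~\ref{fac:cons}, the assignment of $H$ has a consistent extension to all indices in these blocks. By Lemma~\ref{lem:flat}, each exceptional live block $H_\beta$ has a point that agrees with this extension. Replace $H_\beta$ by that point, and call the result $F'$.

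Freezing a block raises the cost by at most $g$. So $\cost(F')\leq\cost(F)+113J^{10}$, and $F'$ is a restriction of level $j+1$. It lies in a single cell of $U_q\setminus U_p$. Hence it is swept during $[p,q]$ and satisfies (b).

Finally, let $T$ and $w$ be as in (c). No block of $T$ is exceptional. By Lemma~\ref{lem:msl}, the probability that exactly one of $\omega$ and $\omega^{T\leftarrow w}$ lies in $U_p$ is at most $1/100+O(J^{-1/2})\leq1/20$. Together with~\eqref{eq:half}, this proves (c).
\end{proof}

\subsection{Forcing large coefficients}

\begin{restated}
Every semantic cutting planes refutation of $\Phi_n$ in space $s$ with coefficients of magnitude at most $W$ satisfies $s\log(nW+1)\geq J\geq n^{1/150}$.
\end{restated}

\paragraph{Proof idea.} We apply Lemma~\ref{lem:round} $J$ times and fix a time $t$ that lies in all the intervals. We then choose one move for each round, starting from the last. In round $j$, property (c) supplies a move that crosses the boundary of $U_{p_j}$. Property (b) says that the moves of later rounds do not cross it. Property (a) transfers both statements from time $p_j$ to time $t$.

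\begin{proof}
Assume~\eqref{eq:assume}. The set $F_0=\Omega$, with the empty assignment, is a restriction of level $0$ that is swept during $[0,L]$. For $j=0,\ldots,J-1$, apply Lemma~\ref{lem:round} to $F_j$ to obtain $p_j$, $q_j$ and $F_{j+1}$. We write $\rho_j$, $I_j$, $\mu_j$, $\nu_j$ and $F_{j,\beta}$ for the objects associated with $F_j$. Let $t=p_{J-1}$. The intervals are nested, so $p_j\leq t<q_j$ for every $j$.

Let $\mathcal G_j$ be the grid on $F_j$ generated by $\C_t$ and $\C_{p_j}$. Call a class $R$ of $\mathcal G_j$ \emph{good} if
\[
\mu_j(R)\geq\varepsilon2^{-4J}\qquad\text{and}\qquad\norm{\varphi_R-\mu_j(R)}\leq\frac{\mu_j(R)}{4B},
\]
where $\varphi_R$ is taken with respect to $F_j$. Each block has at most $2^{4J}$ classes. By point 1 of Lemma~\ref{lem:pm}, the classes of a block that are not good have total measure at most $\varepsilon+4B\varepsilon\leq5B\varepsilon$. Also, a good class of a live block has density at least
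\begin{equation}
\label{eq:density}
m^{-g}\cdot2^{-5Jg}\cdot\varepsilon2^{-4J}\geq2^{-6J^4}
\end{equation}
in the full space $\Omega_\beta$.

For $j=J-1,\ldots,0$, we will choose distinct blocks $\beta_j$, with $\beta_j$ live in $F_j$, and two good classes $A_j^0,A_j^1$ of $\mathcal G_j$ in block $\beta_j$. For $\ell\in\C_t$, the function $\ell_{\beta_j}$ is constant on each of these classes, so we can define the integer
\[
e_j(\ell)=\ell_{\beta_j}(A^1_j)-\ell_{\beta_j}(A^0_j).
\]
We will ensure that for each $j$ some gate $\ell\in\C_t$ satisfies
\begin{equation}
\label{eq:ladder}
e_j(\ell)>\sum_{i>j}\max\{e_i(\ell),0\}.
\end{equation}

Suppose that the choices have been made for all $i>j$. Let $T=\{\beta_i:i>j\}$ and $O=\prod_{\beta\notin T}F_{j,\beta}$. For a vector of bits $\theta=(\theta_i)_{i>j}$, let $A^\theta=\prod_{i>j}A_i^{\theta_i}$. (When $j=J-1$, the set $T$ and the vector $\theta$ are empty.) Every block of $T$ is live in $F_{j+1}$, and $A^\theta\subseteq\prod_{\beta\in T}F_{j+1,\beta}$.

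For $o\in O$, let $(\theta,o)$ denote any point of $A^\theta\times\{o\}$. The values of the gates of $\C_t$ do not depend on which point is taken. By property (b), the values of the gates of $\C_{p_j}$ do not depend on $\theta$ either.

\paragraph{Passing from time $p_j$ to time $t$.} Call $o\in O$ \emph{good} if all its blocks lie in good classes of $\mathcal G_j$. Let $\Bad_\theta$ be the set of good $o$ with $(\theta,o)\in U_t\triangle U_{p_j}$. We show that $\Bad_\theta$ is small.

The set $\Bad_\theta$ is a disjoint union of products $R$ of good classes. Fix one such $R$, and let $E=A^\theta\times R$. Let $\sigma$ be the assignment that consists of $\rho_j$ and, for each $i>j$, the part of $\rho_i$ inside $\beta_i$. It is a sub-assignment of $\rho_J$, so it is consistent and $|\sigma|\leq d/4$.

Now take a uniform point of $E$. Its image $z$ agrees with $\sigma$, and its blocks are independent. In each block, the remaining coordinates of $z$ have density $1+h_\beta$ with respect to the uniform distribution, where $\norm{h_\beta}\leq1/(4B)$. For $\beta\notin T$ this is the definition of a good class of $\mathcal G_j$, and for $\beta=\beta_i$ it is the definition of a good class of $\mathcal G_i$. The product of these densities is $1+h$ with $\norm h\leq e^{1/4}-1<1/2$. By points 2 and 3 of Fact~\ref{fac:cons},
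\[
\nu_j(E)=\mu_j(E)\cdot2^{|\sigma|-|\rho_j|}\,\frac{\pE[\one_\sigma(1+h)]}{\pE[\one_{\rho_j}]}\geq\frac{\mu_j(E)}2.
\]
Summing over $R$ and using~\eqref{eq:density}, we obtain
\begin{equation}
\label{eq:lower}
\nu_j(A^\theta\times\Bad_\theta)\geq\frac12\cdot2^{-6J^5}\cdot\frac{|\Bad_\theta|}{|O|}.
\end{equation}

For an upper bound, refine $\mathcal G_j$ in each block $\beta_i\in T$ by the two sides of the rectangle $A_i^{\theta_i}$. Each partition now has at most $2^{2J+1}$ parts, so this is still a grid. In it, both $A^\theta\times\Bad_\theta$ and its superset $F_j\cap(U_t\triangle U_{p_j})$ are unions of cells. By point 3 of Lemma~\ref{lem:pm}, their difference has pseudo-measure at least $-\zeta$. By property (a),
\[
\nu_j(A^\theta\times\Bad_\theta)\leq\delta+\zeta\leq2\delta.
\]
With~\eqref{eq:lower}, this gives $|\Bad_\theta|/|O|\leq4\delta\,2^{6J^5}$.

Call $o$ \emph{clean} if it is good and lies in none of the sets $\Bad_\theta$. A uniform $o\in O$ fails to be clean with probability at most
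\[
5B^2\varepsilon+2^J\cdot4\delta\,2^{6J^5}\leq6B^2\varepsilon.
\]
For clean $o$ and every $\theta$, we have $(\theta,o)\in U_t$ if and only if $(\mathbf 0,o)\in U_{p_j}$.

\paragraph{Choosing the move.} Pick $o',o''\in O$ independently and uniformly. Walk from $o'$ to $o''$ by replacing one block at a time, in a fixed order. The walk has at most $B+1$ points, each uniform on $O$. So all of them are clean except with probability at most $12B^3\varepsilon=12/J$. By property (c), with probability at least $1/25$ we have $(\mathbf 0,o')\notin U_{p_j}$ and $(\mathbf 0,o'')\in U_{p_j}$.

Since $12/J<1/25$, there are clean points $o^0,o^1$ that differ in exactly one block and satisfy $(\mathbf 0,o^0)\notin U_{p_j}$ and $(\mathbf 0,o^1)\in U_{p_j}$. Let $\beta_j$ be this block. It is outside $T$, and it is live in $F_j$ because it has two distinct points. Let $A_j^0$ and $A_j^1$ be the classes of $o^0$ and $o^1$ in this block. They are good. Since both points are clean,
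\[
(\mathbf 0,o^1)\in U_t\qquad\text{and}\qquad(\theta,o^0)\notin U_t\quad\text{for every }\theta.
\]
Let $\ell\in\C_t$ be violated at $(\mathbf 0,o^1)$, and set $\theta_i=1$ exactly when $e_i(\ell)>0$. Then
\[
\ell(\mathbf 0,o^0)+e_j(\ell)=\ell(\mathbf 0,o^1)>0\geq\ell(\theta,o^0)=\ell(\mathbf 0,o^0)+\sum_{i>j}\max\{e_i(\ell),0\}.
\]
This is~\eqref{eq:ladder}, and the construction is complete.

\paragraph{The contradiction.} For $\ell\in\C_t$, let $P_j(\ell)=1+\sum_{i\geq j}\max\{e_i(\ell),0\}$. Then $P_J(\ell)=1$ and $P_j(\ell)\geq P_{j+1}(\ell)$. The $e_i(\ell)$ are integers, so a gate satisfying~\eqref{eq:ladder} has $P_j(\ell)\geq2P_{j+1}(\ell)$. Hence $\prod_{\ell\in\C_t}P_0(\ell)\geq2^J$.

On the other hand, the blocks $\beta_i$ are distinct, so each variable contributes at most $W$ to $P_0(\ell)$. Thus $P_0(\ell)\leq nW+1$. It follows that $(nW+1)^s\geq2^J$, contradicting~\eqref{eq:assume}.
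\end{proof}

\begin{corollary}
\label{cor:ct}
For large $n$, every semantic cutting planes refutation of $\CT_n$ in space $s$ with coefficients of magnitude at most $W$ satisfies $s\log(nW+1)\geq n^{1/150}$.
\end{corollary}

\begin{proof}
A clause of $\CT_n$ is falsified by a single assignment. That assignment falsifies some clause of $\Phi_n$, which therefore implies the given clause. So a semantic refutation of $\CT_n$ is also a semantic refutation of $\Phi_n$.
\end{proof}

\section{Proof of the Structural Lemma (Lemma~\ref{lem:msl})}
\label{sec:msl}

\paragraph{Proof overview.} As in critical index arguments~\cite{Ser,DGJSV,CSS}, we separate the large contributions to a gate from the small ones. Here the contributions are independent random variables with arbitrary distributions. We place the cutoff so that about $r$ of them are expected to be large. The large contributions then spread out the sum on a scale that $k$ small contributions can rarely bridge.

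\begin{proof}[Proof of Lemma~\ref{lem:msl}]
Fix $\ell\in\C$. For uniform $\omega\in F$, the variables $Z_\beta=\ell_\beta(\omega_\beta)$ are independent and take finitely many values. Let $M_\beta$ be a median of $Z_\beta$. Let $\tau_\ell$ be the least $\tau\geq0$ with
\[
\sum_\beta\Pr\bigl[|Z_\beta-M_\beta|>\tau\bigr]\leq r.
\]
Define $\Typ_\beta$ to be the set of points of $F_\beta$ at which $|Z_\beta-M_\beta|\leq\tau_\ell$ for every gate $\ell\in\C$. Point 1 follows by a union bound.

For point 2, call $\ell$ \emph{balanced} at $\omega$ if $\tau_\ell>0$ and $|\ell(\omega)|\leq2k\tau_\ell$. We claim that this has probability $O(k/\sqrt r)$. We may assume that $\tau=\tau_\ell>0$. Let $\xi_\beta=\Pr[|Z_\beta-M_\beta|\geq\tau]$. By the minimality of $\tau$, we have $\sum_\beta\xi_\beta>r$.

Consider a closed interval of length $\tau/2$. If it contains $M_\beta$, then $Z_\beta$ lies outside it with probability at least $\xi_\beta$. If it does not, then $Z_\beta$ lies outside it with probability at least $1/2$. So $1-Q(Z_\beta,\tau/2)\geq\xi_\beta/2$, and Theorem~\ref{thm:KR} gives
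\[
Q\bigl(\ell(\omega),\tau/2\bigr)\leq c_0\sqrt{2/r}.
\]
The interval $[-2k\tau,2k\tau]$ is covered by $O(k)$ intervals of length $\tau/2$. This proves the claim.

Except with probability $\sum_{\beta\in T}\eta_\beta+O(sk/\sqrt r)$, we have $\omega_\beta\in\Typ_\beta$ for all $\beta\in T$ and no gate of $\C$ is balanced at $\omega$. For such $\omega$, every gate satisfies $|\ell(\omega)-\ell(\omega^{T\leftarrow w})|\leq2k\tau_\ell$. If $\tau_\ell=0$, the two values are equal. Otherwise $|\ell(\omega)|>2k\tau_\ell$, so they have the same sign.
\end{proof}

\section{Proof of the Pseudo-measure Lemma (Lemma~\ref{lem:pm})}
\label{sec:pm}

\paragraph{Proof overview.} The first two points hold because the partition of the tables does not depend on the pointers. A class therefore usually reveals almost nothing about the selected entries. The other three points need an exponentially small error. For these, we cut each cell into pieces on which some coordinates of $z$ are fixed and the rest are nearly uniform. The pseudo-measure of a piece is then governed by whether its fixed values are consistent.

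\begin{proof}[Proof of Lemma~\ref{lem:pm}]
Write $\mu=\mu_F$ and $\nu=\nu_F$, and let $\rho$ and $I$ belong to $F$.

\paragraph{Points 1 and 2.} Point 1 is trivial for a frozen block. Let $\beta$ be live, and let $Y'$ be a part of $Y_\beta$ of relative size $\alpha=|Y'|/|Y_\beta|$. By the triangle inequality, the classes with table side $Y'$ contribute at most
\[
\alpha\E_{x\in X_\beta}\ \sum_{\emptyset\neq S\subseteq\beta\setminus I}2^{|S|}\Bigl|\E_{y\in Y'}\prod_{i\in S}y_{i,x_i}\Bigr|
\]
to the sum. If $\alpha\geq2^{-5g}$, then $Y'$ has density at least $2^{-5(j+1)g}\geq2^{-9J^4}$, and Lemma~\ref{lem:flat} bounds the contribution by $\alpha\varepsilon/2$. In any case it is at most $\alpha3^g$. So the parts with $\alpha<2^{-5g}$ contribute at most $2^{3J-5g}3^g\leq\varepsilon/2$ in total. This proves point 1.

For a cell $E=\prod_\beta R_\beta$, Fact~\ref{fac:cons} gives
\[
|\nu(E)-\mu(E)|\leq\norm{\varphi_E-\mu(E)}=\prod_\beta\norm{\varphi_{R_\beta}}-\mu(E).
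\]
By point 1, the sum of this quantity over all cells is at most $(1+\varepsilon)^B-1\leq2B\varepsilon$. This proves point 2.

\paragraph{Cutting one block into pieces.} A frozen block is a single piece. Let $\beta$ be live, and let $G=\beta\setminus I$. We apply the density-restoring procedure of~\cite{GPW} to each part of $X_\beta$. Let $X'$ be what remains of the part. While $X'\neq\emptyset$, choose an inclusion-maximal $K\subseteq G$ for which some $a\in[m]^K$ has
\[
\Pr_{x\in X'}[x_K=a]\geq m^{-|K|/2}.
\]
The empty set always qualifies. Remove $X''=\{x\in X':x_K=a\}$ from $X'$. By the maximality of $K$, the set $X''$ is spread on $G\setminus K$. Assign to $X''$ the number $u=\log(|X_\beta|/|X'|)$, where $X'$ is taken just before the removal. Within one part, the sets $X''$ with $u\geq v$ have total size at most $2^{-v}|X_\beta|$. So for uniform $x\in X_\beta$ we have $\Pr[u\geq v]\leq2^{3J-v}$, and
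\begin{equation}
\label{eq:u}
\E\bigl[2^{u/2}\bigr]\leq\int_0^\infty\min\{1,2^{3J}\lambda^{-2}\}\,d\lambda=2^{3J/2+1}.
\end{equation}

For each $X''$, split every part of $Y_\beta$ according to the entries $(y_{i,a_i})_{i\in K}$. This gives at most $2^{3J+g}\leq2^{2g}$ sets $Y''$. If $|Y''|\geq2^{-5g}|Y_\beta|$, then $X''\times Y''$ is a \emph{large piece}, and its newly fixed indices are those of $K$. Otherwise, we split $X''\times Y''$ into single points. These are \emph{small pieces}, and their newly fixed indices are all of $G$. The small pieces have total measure at most $2^{-3g}$.

Every piece lies within a class. A large piece satisfies the conditions for a live block at level $j+1$, and a small piece is frozen. Let $K_P$ be the set of newly fixed indices of a piece $P$, and let $\sigma_i$ be the value of $z_i$ on $P$ for $i\in K_P$. By Lemma~\ref{lem:flat},
\begin{equation}
\label{eq:piece}
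\varphi_P=\mu(P)\,(1+h_P)\prod_{i\in K_P}(1+\sigma_iz_i),\qquad\norm{h_P}\leq\varepsilon,
\end{equation}
where $h_P$ depends only on $z_{G\setminus K_P}$. (For a small piece, $h_P=0$.) In particular, $\norm{\varphi_P}\leq(1+\varepsilon)3^{|K_P|}\mu(P)$.

Let $c_P$ be the change in cost when $F_\beta$ is replaced by $P$. For a small piece, $c_P\leq g$. For a large piece we have $|X''|\geq m^{-|K_P|/2}\,2^{-u}|X_\beta|$, and so
\[
c_P\leq u+|K_P|-\tfrac12|K_P|\log m.
\]
Since $m$ is large, this gives $3^{|K_P|}2^{c_P/2}\leq2^{u/2}$. By~\eqref{eq:u},
\begin{equation}
\label{eq:moment}
\sum_P\mu(P)\,3^{|K_P|}\,2^{c_P/2}\leq2^{3J/2+1}+2^{-3g}\,3^g\,2^{g/2}\leq2^{2J}.
\end{equation}

\paragraph{Products of pieces.} The products $H=\prod_\beta P_\beta$ of pieces partition $F$, and each lies within a cell. Each $H$ comes with an assignment $\sigma$ that extends $\rho$, and with the cost $\cost(F)+\sum_\beta c_{P_\beta}$. By~\eqref{eq:piece},
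\begin{equation}
\label{eq:box}
\nu(H)=\mu(H)\cdot2^{|\sigma|-|\rho|}\,\frac{\pE[\one_\sigma(1+h)]}{\pE[\one_\rho]},\qquad\norm h\leq(1+\varepsilon)^B-1<1.
\end{equation}
Call $H$ \emph{cheap} if $\sum_\beta c_{P_\beta}\leq12J^{10}=12JB$. In that case $\cost(H)\leq120(j+1)J^{10}$, and so $|\sigma|\leq d/4$. Call $H$ \emph{regular} if it is cheap and $\sigma$ is consistent. A regular $H$ is a restriction of level $j+1$ that refines $F$. There are three kinds of products.
\begin{itemize}
\item If $H$ is regular, then $\nu(H)\geq0$, by~\eqref{eq:box} and Fact~\ref{fac:cons}.
\item If $H$ is cheap but not regular, the same two statements give
\[
|\nu(H)|\leq\mu(H)\cdot2^{|\sigma|}\cdot2\cdot2^{-3d/4}\leq2^{1-d/2}\mu(H).
\]
\item By~\eqref{eq:prod} and~\eqref{eq:moment}, the sum of $|\nu(H)|$ over all $H$ that are not cheap is at most
\[
2^{-6JB}\prod_\beta\Bigl(\sum_P\norm{\varphi_P}\,2^{c_P/2}\Bigr)\leq2^{-6JB}(1+\varepsilon)^B\,2^{2JB}\leq2^{1-4JB}.
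\]
\end{itemize}
Since $d=\Omega(J^{12})$, we conclude that
\begin{equation}
\label{eq:irregular}
\sum_{H\text{ not regular}}|\nu(H)|\leq2^{1-d/2}+2^{1-4JB}\leq\zeta.
\end{equation}

\paragraph{Points 3, 4 and 5.} The set $E$ is a disjoint union of products of pieces. The regular ones have nonnegative pseudo-measure, so point 3 follows from~\eqref{eq:irregular}. If $\nu(E)>\zeta$, then by~\eqref{eq:irregular} the set $E$ contains a regular product. This is point 4.

For point 5, suppose that all points of $E$ falsify a clause of $\Phi_n$ obtained from the clause $A$ of $\psi$, and that $\nu(E)>\zeta$. Let $H\subseteq E$ be regular. By Fact~\ref{fac:cons}, its assignment has a consistent extension to the three variables of $A$, and this extension satisfies $A$. By Lemma~\ref{lem:flat}, some $\omega\in H$ has $z(\omega)$ agreeing with the extension. But $z(\omega)$ falsifies $A$ for every $\omega\in E$, a contradiction.
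\end{proof}

\end{document}
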